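\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\sE}{{\mathsf E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{coro}[theorem]{Corollary}

\begin{document}

\title[Stochastic dynamics from chaotic boundary conditions]
{Homogenized stochastic dynamics of deterministic partial differential equations with chaotic dynamical boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
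The heat equation in a periodically perforated two-dimensional medium is considered. Each hole carries an expanding map, which sets the flux in a dynamical boundary condition and depends in turn on the local value of the solution. The evolution is deterministic. Only the initial states of the maps are drawn at random, from Lebesgue measure.

Near a pitchfork bifurcation of the averaged flux, the homogenized model is shown to be the dynamical $\Phi^4_2$ equation, a renormalized stochastic partial differential equation driven by space-time white noise. The strength of the noise is a Green--Kubo sum, and the nonlinearity is the third order response of the maps. Under a dissipativity condition the approximation is valid for all times, and time averages along deterministic orbits converge to the Euclidean $\Phi^4_2$ measure as the period tends to zero.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

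Stochastic partial differential equations (SPDEs) are used as macroscopic models for media whose small scales move too quickly and too irregularly to be resolved. The noise stands for those scales. To justify such a model, one should start from the unresolved motion and obtain both the equation and its noise in a limit.

Wang and Duan \cite{WD} studied a medium with many small holes and a dynamical boundary condition on each of them. They found that a random force on the boundaries reappears after homogenization as a random force in the bulk. Their motivation was the agitation caused by microscopic interactions at the interfaces of a composite. In their model, however, this agitation is already a Wiener process, correlated on the macroscopic scale, and the same process drives the limit. The question behind their work therefore remains: can microscopic activity on the boundaries \emph{create} a macroscopic SPDE?

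We show that it can, for a microscopic evolution that contains no noise. Let $D_\e$ be the two-dimensional torus with holes of size and period $\e$. The $k$th hole has an internal state $\theta_k$. At the multiples of the time $\e^2$, the mean $y_k$ of $u_\e$ over its boundary is recorded, and $\theta_k$ is advanced by an expanding map:
\begin{align*}
\p_t u_\e&=\Delta u_\e&&\text{in }D_\e,\\
\e\,\p_t u_\e&=-\p_\nu u_\e+\e^{-1/3}\big[g(\theta_k,y_k)-by_k\big]&&\text{on the $k$th hole},\\
\theta_k&\mapsto T_{y_k}(\theta_k).
\end{align*}
The coupling goes both ways, and the maps run on the same time scale as diffusion across one cell. Let $\bar g(y)$ be the mean of $g(\cdot,y)$ under the smooth invariant measure of $T_y$. We assume a reflection symmetry, so that $\bar g(y)=b_0y-\lambda y^3+O(y^5)$, and we take $\lambda>0$. For $b$ in a critical window near $b_0$, we prove that $\e^{-2/3}u_\e$ converges in distribution to the solution of
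\begin{equation}\label{limit}
\p_t\Phi=\operatorname{div}(A\nabla\Phi)+\beta\big(a\Phi-\lambda:\!\Phi^3\!:+\,\sigma\xi\big),
\end{equation}
where $\xi$ is space-time white noise (Theorem \ref{macro}). The constants $A$ and $\beta$ come from the cell problem, $a$ is the position of $b$ in the window, and $\sigma^2$ is the Green--Kubo variance of $g(\cdot,0)$. If the averaged flux is dissipative, the convergence holds uniformly in time, and the long time statistics of the deterministic system converge to the Gibbs measure of \eqref{limit} (Theorem \ref{long} and Corollary \ref{ergodic}).

In the example of Remark \ref{example}, the heat equation and its boundary condition are linear, and $g$ does not depend on $y$. The cubic term in \eqref{limit} is then produced entirely by the reaction of the maps to the field. The limit is reversible, although the microscopic evolution is dissipative and not invertible.

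\medskip

The difficulty lies in this reaction. In cell units the flux has a small amplitude $\delta=\e^{2/3}$, the solution has size $\delta$, and the nonlinearity is a part of $g$ of size $\delta^3$. We must identify that part for $\delta^{-3}$ chaotic variables over $\delta^{-3}$ steps, while a perturbation of size $\delta$ destroys an individual orbit in about $\log(1/\delta)$ steps. We do so by resampling the symbolic itinerary in a small space-time box. Repeating this replaces $g$ by a local polynomial in the actual field $y$, plus a conditionally centered term and an error of fourth order (Theorem \ref{elim}). The centered term becomes white noise.

The description of coupled maps by a spin system in space-time goes back to Bunimovich and Sinai \cite{BS}; see also \cite{BK96}. We also use telescoping arguments for weakly dependent sums \cite{Rio}, the cumulant expansion as in \cite{KKP}, self-improving bounds in the sense of stochastic domination \cite{EKY}, and the decomposition of Da Prato and Debussche \cite{DPD}.

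\medskip

Homogenization in perforated domains with a prescribed Wiener process was also studied in \cite{WCD,CDZ,BEM}, and homogenization of singular SPDEs with a prescribed white noise in \cite{CX,HS}. Mourrat and Weber \cite{MW1} derived the $\Phi^4_2$ equation from the stochastic Ising--Kac model. Related universality theorems for random microscopic models are in \cite{HX,SX}.

For finitely many slow variables, the emergence of noise from fast chaos is well understood. See \cite{GM,KM} for skew products and \cite{Dol,DL,DSL} for systems with feedback. For spatially extended systems, the closest results are those of Bricmont and Kupiainen \cite{BK13} and of Canestrari, Liverani and Olla \cite{CLO}. In both, the fast variables evolve independently of the slow ones, and the limit is a deterministic linear heat equation. Gaussian fluctuations for maps with mean field coupling are studied in \cite{Cheng}.

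Miller and Huse \cite{MH} argued from simulations that a planar chaotic lattice with Ising symmetry has the large scale statistics of an equilibrium system; see also \cite{Egolf}. Beck \cite{Beck} proposed chaotic maps as the source of the noise in stochastic quantization. Our theorems establish a weak coupling form of this picture. They do not concern critical exponents at fixed coupling. Specially built piecewise linear maps can imitate a given Markov chain \cite{GMK}, but no such structure is assumed here. To our knowledge, this is the first derivation of a nonlinear SPDE with space-time white noise from a general class of extended chaotic systems with feedback.

\medskip

The model is formulated in \S\ref{s2}, and its deterministic properties are proved in \S\ref{s3}. Resampling is developed in \S\ref{s4}. The homogenized model is derived in \S\ref{s5}, and long times are treated in \S\ref{s6}.

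\section{Problem formulation}\label{s2}

From now on we use cell units. Let $Y=[0,1)^2$, and let $S$ be a nonempty open set with smooth boundary such that $\overline S\subset(0,1)^2$ and $Y^*=Y\setminus\overline S$ is connected. For a large integer $N=1/\e$, put
$$
\delta=N^{-2/3},\qquad \Lambda=(\Z/N\Z)^2,\qquad \Gamma_k=k+\p S\quad(k\in\Lambda).
$$
Let $D_N$ be $\R^2/N\Z^2$ with the holes $k+\overline S$ removed. Define a number $\beta$ and a positive definite matrix $A$ by
$$
\beta=\frac{|\p S|}{|Y^*|+|\p S|},\qquad
\kappa\cdot A\kappa=\frac1{|Y^*|+|\p S|}\min_{w\text{ periodic}}\int_{Y^*}|\kappa+\nabla w|^2 .
$$

The maps are specified by their inverse branches $h_\omega$, where $\omega$ runs over a finite set of \emph{digits}.

\smallskip
\noindent(H1) The functions $h_\omega:[0,1]\times\R\to[0,1]$ and $g_\omega:[0,1]\times\R\to\R$ are smooth and bounded with all their derivatives, and $0<\gamma_0\le|\p_xh_\omega(x,y)|\le\gamma<1$. For each $y$, the intervals $h_\omega([0,1],y)$ cover $[0,1]$ and have disjoint interiors. On the interval with digit $\omega$, we set $T_y=h_\omega(\cdot,y)^{-1}$ and $g(\cdot,y)=g_\omega(\cdot,y)$.

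\smallskip
\noindent(H2) For some involution $\omega\mapsto\bar\omega$,
$$
h_{\bar\omega}(1-x,-y)=1-h_\omega(x,y),\qquad g_{\bar\omega}(1-\theta,-y)=-g_\omega(\theta,y).
$$

We recall the standard facts about a single map $T_y$; they hold uniformly for bounded $y$ \cite{Baladi,GL}. It has a unique absolutely continuous invariant probability $\mu_y$, whose density is smooth in $(\theta,y)$. It also has the following mixing property.

\smallskip
\noindent(M) Start an orbit from Lebesgue measure or from $\mu_y$, and condition on all its digits before time $n$. Then the law of its position at time $n+j$ is within $Ce^{-cj}$ of $\mu_y$ in total variation.

\smallskip
Thus $\bar g(y)=\int g(\theta,y)\,\mu_y(d\theta)$ is smooth and odd. Put
$$
b_0=\bar g'(0),\qquad\lambda=-\tfrac16\bar g'''(0),\qquad
\sigma^2=\sum_{j\in\Z}\sigma_{|j|},\quad \sigma_j=\int g(\theta,0)\,g(T_0^j\theta,0)\,\mu_0(d\theta).
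$$
\noindent(H3) $\lambda>0$ and $\sigma>0$.

\smallskip
For the results on long times we add a dissipativity condition.

\smallskip
\noindent(H4) $b_0>0$, and $y\,(\bar g(y)-b_0y)<0$ for $y\ne0$.

\smallskip
The microscopic system, with a real parameter $b$, is
\begin{equation}\label{micro}
\begin{aligned}
\p_tu&=\Delta u&&\text{in }D_N,\\
\p_tu&=-\p_\nu u+\delta G(n,k)&&\text{on }\Gamma_k,\quad n<t<n+1,\\
\theta(n+1,k)&=T_{y(n,k)}(\theta(n,k)),&&n=0,1,2,\dots
\end{aligned}
\end{equation}
Here $\nu$ is the exterior normal of $D_N$, and
$$
y(n,k)=\frac1{|\p S|}\int_{\Gamma_k}u(n,\cdot),\qquad G=g(\theta,y)-by .
$$
Initially $u(0,x)=\delta\phi_0(x/N)$ on $\overline{D_N}$, with $\phi_0\in C^\infty(\T^2)$. The probability $\mathbb P$, with expectation $\E$, is Lebesgue measure for $\theta(0)\in[0,1]^\Lambda$. The macroscopic field is
$$
\Phi_N(t,x)=\delta^{-1}y(\lfloor N^2t\rfloor,\lfloor Nx\rfloor),\qquad x\in\T^2 .
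$$

Space-time lattice points are written $z=(n,k)$, and $|\cdot|$ is the sup distance. We denote convolution by $*$, the backward difference in time by $\p_0$, and those in space by $\p_1,\p_2$. Lattice fields vanish at negative times.

We write $F\lesssim F'$ if $|F|\le(\log N)^CF'$ for large $N$. A quantity is \emph{negligible} if it is $O(N^{-j})$ for every $j$. We write $F\prec F'$, or $F=O_\prec(F')$, if $\mathbb P(|F|>N^sF')$ is negligible for every $s>0$. All such bounds are uniform in $z$, including in the time $n$. A bound $\prec$ therefore holds simultaneously at any $N^C$ points.

\medskip

We next recall the meaning of \eqref{limit}. Let $P_t$ be the semigroup, or the heat kernel, of $\operatorname{div}A\nabla$. Let $\cC^s$ be the closure of the smooth functions in the Besov space $B^s_{\infty,\infty}(\T^2)$. Set
$$
X^\tau(t)=\beta\sigma\int_0^{(t-\tau)_+}P_{t-s}\,\xi(ds),\qquad
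C_\tau=\frac{\beta^2\sigma^2\log(1/\tau)}{8\pi\sqrt{\det A}},
$$
$$
H(x,C)=(x,\;x^2-C,\;x^3-3Cx),\qquad \mathcal X=L^q(0,T;\cC^{-\alpha})^3 .
$$

\begin{lemma}[\cite{DPD,MW2,TW}]\label{known}
Let $\alpha>0$ be small, and let $q$ be even and large enough.

{\rm(a)} As $\tau\to0$, $H(X^\tau,C_\tau)$ converges in $L^q(\Omega;\mathcal X)$ to a limit $\mathbf X=(X_1,X_2,X_3)$. Let a subscript $(r)$ denote mollification at scale $r$ in space and past time. There are deterministic functions $C_{(r)}(t)$, lying in every $L^j(0,T)$ with $j<\infty$, such that $H(X^\tau_{(r)},C_{(r)})\to\mathbf X$ in the same sense as $\tau\to0$ and then $r\to0$. Uniformly in $\tau$,
$$
\E\|X^\tau(t)-X^\tau(s)\|^q_{B^{-\alpha}_{q,q}}\le C|t-s|^{\alpha q/4}.
$$

{\rm(b)} For arbitrary $\mathbf X\in\mathcal X$, $a\in\R$, $f\in L^q(0,T;L^\infty)$ and $v(0)\in\cC^{1/2}$, the equation
\begin{equation}\label{dpd}
\p_tv=\operatorname{div}(A\nabla v)+\beta a(v+X_1)-\beta\lambda(v^3+3v^2X_1+3vX_2+X_3)+f
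\end{equation}
has a unique solution in $C([0,T];\cC^{1/2})$, which is continuous in these data. For $T\ge1$, the norm $\|v(1)\|_{\cC^{3/4}}$ is bounded in terms of $a$ and the norms of $\mathbf X$ and $f$, independently of $v(0)$.

{\rm(c)} With $\mathbf X$ from {\rm(a)} and $f=0$, the process $\Phi=X_1+v$ is by definition the solution of \eqref{limit}. It extends to a Markov process on $\cC^{-\alpha}$. Its law converges exponentially fast in total variation, uniformly in the initial datum, to the $\Phi^4_2$ measure $\varpi$, formally proportional to
$$
\exp\Big\{-\frac1{\beta^2\sigma^2}\int_{\T^2}\Big(\nabla\Phi\cdot A\nabla\Phi-\beta a\Phi^2+\frac{\beta\lambda}2:\!\Phi^4\!:\Big)\Big\}\,d\Phi .
$$
\end{lemma}

The references take $A$ to be the identity. A linear change of variables only alters the period lattice, which does not affect their proofs. They also use weighted suprema in time in (b), but $L^q$ norms suffice. Local solvability follows from the same contraction, with H\"older's inequality in time. Testing with $v^{j-1}$, for a fixed large even $j$, gives their inequality
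$$
\frac d{dt}\|v\|_{L^j}^j+c\|v\|_{L^j}^{j+2}\le C\Big(1+\|f(t)\|_\infty+\sum_i\|X_i(t)\|_{\cC^{-\alpha}}\Big)^q .
$$
Hence $\|v(t)\|_{L^j}^j$ is at most $Ct^{-j/2}$ plus the integral of the right side, and the local theory upgrades this to $\cC^{3/4}$.

\section{Basic properties of the microscopic model}\label{s3}

Let $\mathcal S_t$ be the self-adjoint Markov semigroup on $L^2(D_N)\oplus L^2(\p D_N)$ associated with the form $\int_{D_N}|\nabla u|^2$. By Duhamel's formula,
\begin{equation}\label{volterra}
y=y^0+\delta K*G,\qquad K(n,k)=\frac{\mathbf 1_{n\ge1}}{|\p S|}\int_{n-1}^n\langle\mathbf 1_{\Gamma_k},\mathcal S_t\mathbf 1_{\Gamma_0}\rangle\,dt,
\end{equation}
where $y^0(n,k)$ is the mean of $\mathcal S_nu(0)$ on $\Gamma_k$. We have $K\ge0$ and $\sum_kK(n,k)\le1$.

Fix an even, finitely supported probability $p$ on $\Z^2$ with covariance $2A$, which charges $0$ and the unit vectors. To construct it, write $2A-sI$, with $s>0$ small, as a nonnegative combination of matrices $kk^{\top}$ with $k\in\Z^2$. Replacing each $k$ by a large multiple makes the weights as small as needed. Let $p_n$ be the $n$th convolution power of $p$, and put $J(n)=K(n)-\beta p_{n-1}$ for $n\ge1$. Define
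\begin{equation}\label{V}
V(n+1)=p*V(n)+\beta\delta G(n),\qquad V(0,k)=\delta\phi_0(k/N).
\end{equation}

\begin{lemma}\label{kernel}{\rm(\textbf{Kernel estimates})}
For $n\ge1$ and $s\ge0$, with norms taken over $\Lambda$,
\begin{gather}
\sum_kK(n,k)e^{s|k|}\le Cne^{Cs^2n},\qquad \|K(n)\|_2^2+\|p_n\|_2^2\le C(n^{-1}+N^{-2}),\label{k1}\\
\|J(n)\|_1+\|\p_0K(n)\|_1+\|\p_0p_n\|_1\le C\min\{n^{-1}\log2n,\;N^2e^{-cn/N^2}\}.\label{k2}
\end{gather}
Moreover $\|\p_ip_n\|_1\le Cn^{-1/2}\log2n$ for $i=1,2$, and $y^0(n)=p_n*V(0)+O(\delta/N)$ uniformly in $n$.
\end{lemma}

\begin{proof}
The kernels on $\Lambda$ are periodizations of those on $\Z^2$, which we consider first. If $|\nabla\psi|\le s$, the energy identity gives $\|e^\psi\mathcal S_tu\|\le e^{s^2t}\|e^\psi u\|$. Hence $K(n,k)\le Ce^{-c|k|^2/n}$, which implies the first bound.

For $\kappa\in[-\pi,\pi]^2$, let $\mathcal L_\kappa$ be the operator on $L^2(Y^*)\oplus L^2(\p S)$ with form $\int_{Y^*}|(\nabla+i\kappa)w|^2$ on periodic functions. With $f_\kappa=e^{-i\kappa\cdot x}\mathbf 1_{\p S}$, the Floquet decomposition gives
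$$
\widehat K(n,\kappa)=\frac1{|\p S|}\int_{n-1}^n\langle f_\kappa,e^{-t\mathcal L_\kappa}f_\kappa\rangle\,dt .
$$
The family $\mathcal L_\kappa$ is analytic and has compact resolvent. By connectedness, its lowest eigenvalue $E(\kappa)$ vanishes only at $\kappa=0$, where it is simple and the eigenfunction is constant. Near $0$, both $E(\kappa)$ and the spectral weight of $f_\kappa$ at $E(\kappa)$ are analytic, and they are even by complex conjugation. Second order perturbation theory gives $E(\kappa)=\kappa\cdot A\kappa+O(|\kappa|^4)$, and the weight is $|\p S|\beta+O(|\kappa|^2)$. Therefore
$$
|\widehat K(n,\kappa)-\beta e^{-n\kappa\cdot A\kappa}|\le C(|\kappa|^2+n|\kappa|^4)e^{-cn|\kappa|^2}+Ce^{-cn}.
$$
The kernel $\beta p_{n-1}$ obeys the same estimate and the same Gaussian bound. So both kernels differ from $\beta P_n(k)$ by at most
\begin{equation}\label{llt}
C\min\{n^{-2},e^{-c|k|^2/n}\}.
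\end{equation}
Summation over $k$ gives the bounds containing $\log2n$. The other kernel bounds follow from the Fourier series on $\Lambda$, in which $\kappa\in2\pi N^{-1}\Z^2$.

Finally, the mean of $\mathcal S_ne^{i\kappa\cdot x}$ on $\Gamma_k$ is $e^{i\kappa\cdot k}|\p S|^{-1}\langle f_\kappa,e^{-n\mathcal L_\kappa}1\rangle$. This equals $e^{i\kappa\cdot k}(\hat p(\kappa)^n+O(|\kappa|))$, uniformly in $n$. Sum over the Fourier series of $\phi_0$.
\end{proof}

In particular $y=V+\delta J*G+O(\delta/N)$. The space-time $\ell^1$ norms of $J$ and $\p_0K$ are $\lesssim1$, and their parts with $n>N^3$ are negligible.

\begin{lemma}\label{bounded}{\rm(\textbf{Deterministic bounds})}
Assume {\rm(H4)} and $|b-b_0|\le b_0/2$. For large $N$, every orbit satisfies, at all times,
$$
|y|+|V|+|G|\le C,\qquad |y-V|+|\p_0y|\lesssim\delta .
$$
\end{lemma}

\begin{proof}
Let $C_1=2+2\sup|g|/b_0$. Suppose that $|V|\le C_1$ and $|y|\le C_1+1$ up to time $n$. Then $y-V\lesssim\delta$ up to time $n+1$. Write $G=-bV+g-b(y-V)$ in \eqref{V}. Since $p(0)\ge\beta\delta b$,
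$$
\|V(n+1)\|_\infty\le(1-\beta\delta b)C_1+\beta\delta(\sup|g|+b)\le C_1 .
$$
This closes the induction. The bound on $\p_0y$ follows from \eqref{volterra} and Lemma \ref{kernel}.
\end{proof}

We now parametrize orbits by their digits and their final point. In the rest of this section, and in \S\ref{s4}, we allow any $y^0$, any $\delta\in[0,N^{-1/2}]$ and any $b\in[b_0-1,b_0+1]$. Up to time $n$, an orbit with digits $\omega(j,i)$ solves
\begin{equation}\label{backward}
\theta(j,i)=h_{\omega(j,i)}\big(\theta(j+1,i),y(j,i)\big),\qquad y=y^0+\delta K*\big(g_\omega(\theta,y)-by\big).
\end{equation}
Let $\mathbf c(z)=(\p_xh,\p_yh,\p_\theta g,\p_yg-b)(z)$ be the coefficients of the linearization of this system.

\begin{lemma}\label{coordinates}{\rm(\textbf{Symbolic coordinates})}
For large $N$, every array of digits on $[0,n]\times\Lambda$ and every $\theta(n+1)\in[0,1]^\Lambda$ determine a unique solution of \eqref{backward}. With respect to counting measure times Lebesgue measure, the law of $(\omega,\theta(n+1))$ has density
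\begin{equation}\label{density}
\exp\sum_{z\in[0,n]\times\Lambda}\big(\log|\p_xh(z)|+\rho(z;\delta,\mathbf c)\big).
\end{equation}
The function $\rho$ is defined for all bounded arrays $\mathbf c$ with first component in $[-\gamma,\gamma]$. It vanishes at $\delta=0$, and its derivatives of each order in $(\delta,\mathbf c)$ are bounded in the sup norm. Moreover
\begin{equation}\label{rho}
|\rho(z;\delta,\mathbf c)-\rho(z;\delta,\mathbf c')|\le C\sup_{z'}e^{-c|z-z'|}|\mathbf c(z')-\mathbf c'(z')|,
\end{equation}
where $z'$ runs over the points not later than $z$.
\end{lemma}

\begin{proof}
Choose $s_0>0$ with $\gamma e^{s_0}<1$. For a site $k$, use the norm
\begin{equation}\label{weight}
\|f\|=\sup_{j,i}e^{s_0(n-j)+s_1|i-k|}|f(j,i)| .
\end{equation}
By \eqref{k1}, convolution with $K$ is bounded in this norm if $s_1\ge0$ is small. The right side of \eqref{backward} is then a contraction for $\|\theta\|+N^{1/4}\|y\|$, uniformly in $n$ and $N$. The same holds for its linearization, and also when $s_0,s_1$ are halved.

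Every initial point has at least one itinerary through the closed intervals. If $\theta(n+1)$ is interior to the cube, the corresponding orbit avoids all endpoints, so its itinerary is unique. The boundary of the cube has a null image. Thus the density is $|\det\p\theta(0)/\p\theta(n+1)|$.

Let $L(j)=\p y(j)/\p\theta(j)$, with the digits before time $j$ fixed. Differentiating \eqref{backward} gives
$$
(1-\p_yh\,L(j))\,d\theta(j)=\p_xh\,d\theta(j+1),
$$
where $\p_xh$ and $\p_yh$ are diagonal matrices. This proves \eqref{density} with
$$
\rho(j,k)=\sum_{m\ge1}\frac1m\big[(\p_yh\,L(j))^m\big]_{kk}.
$$
The $k$th column of $L(j)$ comes from the linearized system with the $k$th unit vector as final datum. The solution of that system is bounded in the norm \eqref{weight} centered at $(j,k)$, and so are its derivatives in $(\delta,\mathbf c)$. In particular $|L_{ik}(j)|\le C\delta e^{-s_1|i-k|}$, and the series converges.

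For two arrays $\mathbf c,\mathbf c'$, the difference of the solutions solves one linearized system with a source given by $\mathbf c-\mathbf c'$ times the other solution. In the norm with halved exponents, this source is bounded by the right side of \eqref{rho}. Inserting the resulting bound in the series proves \eqref{rho}.
\end{proof}

\section{Local resampling and some preliminary results}\label{s4}

Throughout this section $y$ stays in a fixed bounded set. For $z=(n,k)$, let
$$
B_M(z)=\{(j,i):(n-M)_+\le j\le n,\ |i-k|\le M\}.
$$

\begin{defn}
The symbolic data $\zeta$ of $B_M(z)$ are the digits on $B_M(z)$ and the points $\theta(n+1,i)$ with $|i-k|\le M$. The remaining coordinates of Lemma \ref{coordinates} generate the $\sigma$-field $\cG_M(z)$. A local function of range $M$ at $z$ is a function $F(\delta,b,y,\zeta)$, with $y\in\R^{B_M(z)}$, which is smooth in its continuous variables. We write $\|F\|_r$ for its $C^r$ norm in these variables over bounded $y$.
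\end{defn}

Evaluating a local function on the orbit gives a random variable. For arbitrary $y$ and $\zeta$, the first equation in \eqref{backward} defines $\theta$ on the box. It therefore defines $g_\omega(\theta,y)$ there, which we denote by $g[y,\zeta]$. The derivatives of $g[y,\zeta]$ are bounded, because $\gamma<1$. The symmetry (H2) acts on local functions by $(y,\omega,\theta)\mapsto(-y,\bar\omega,1-\theta)$.

We also put $g^\circ=g_\omega(\theta,0)$. The \emph{free law}, with expectation $\E^\circ$, is the law of independent stationary orbits of $T_0$.

\begin{lemma}\label{resample}{\rm(\textbf{Local resampling})}
Let $\log^2N\le M\le N^{1/10}$ and $z=(n,k)$.

{\rm(a)} Suppose that the coordinates of two orbits differ only in the symbolic data of $B_M(z)$. Then their values of $(\theta,y)$ at $z'=(j,i)$, $j\le n$, differ by at most
$$
C\min\{e^{-c(n-M-j)},\;e^{CM-c|z-z'|}\}.
$$
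In particular, let $F$ have range $R$ at such a point $z'\notin B_{R+M^2}(z)$, with $\|F\|_1\le N^C$. Then $F$ is $\cG_M(z)$-measurable up to a negligible error.

{\rm(b)} There is a linear operator $\sE_M$, taking local functions of range $M$ to local functions of range $M^2$, such that $\|\sE_MF\|_r\le M^{C_r}\|F\|_r$. If $\|F\|_1\le N^C$, then $\E[F\,|\,\cG_M(z)]-\sE_MF$ is negligible. The operator commutes with the symmetry, and with translations when $n\ge M^2$. At $\delta=0$, it is the conditional expectation for independent sites driven by the given $y$ and started from Lebesgue measure at time $(n-M^2)_+$.
\end{lemma}

\begin{proof}
Write $B=B_M(z)$ and $B'=B_{M^2}(z)$. The second orbit solves the system \eqref{backward} of the first, with bounded defects in $h$ and $g$ supported on $B$. Part (a) follows from the contraction in the norm \eqref{weight}, first with $s_1=0$ and then with $s_1>0$.

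For (b), take $y$ and $\zeta$ on $B'$, and let $\zeta'$ agree with $\zeta$ outside the symbolic data of $B$. Define $y'$ on $B'$ by
\begin{equation}\label{yprime}
y'=y+\delta K*\big(\mathbf 1_{B'}\{g[y',\zeta']-g[y,\zeta]-b(y'-y)\}\big).
\end{equation}
Since $\delta M^2$ is small, this is a contraction in the sup norm. We have $|y'-y|\le C\delta M^2$, and the derivatives of $y'$ are bounded by powers of $M$. Let $\mathbf c'$ be the coefficients along $(y',\zeta')$, set to zero outside $B'$. Put
$$
\mathcal H=\sum_{z'\in B'}\big(\log|\p_xh(z')|+\rho(z';\delta,\mathbf c')\big),\qquad
\sE_MF=\frac{\int F(\delta,b,y',\zeta')\,e^{\mathcal H}\,d\zeta'}{\int e^{\mathcal H}\,d\zeta'} .
$$
Here $\p_xh$ is evaluated along $(y',\zeta')$, and the integrals run over the symbolic data of $B$. The derivatives of $\mathcal H$ are bounded by powers of $M$. Those of $\sE_MF$ are polynomials in averages of products of derivatives of the integrand $F$ and of $\mathcal H$. This gives the norm bound. The invariances and the description at $\delta=0$ can be read from the formula.

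It remains to compare with the true orbit obtained by substituting $\zeta'$ for $\zeta$. By (a), its field solves \eqref{yprime} up to a negligible error, so it is negligibly close to $y'$ on $B'$. Next compare the change of $\mathcal H$ under this substitution with the change of the exponent in \eqref{density}. By (a) and \eqref{rho}, the terms with $|z'-z|\ge M^2/2$ contribute negligibly to both changes. For the other terms, \eqref{rho} shows that cutting the coefficients outside $B'$ has a negligible effect. Hence the true conditional density is $e^{\mathcal H}/\int e^{\mathcal H}$, up to a negligible relative error.
\end{proof}

A first consequence is the averaging estimate
\begin{equation}\label{frozen}
\sE_Mg(z)-\bar g(y(z))\lesssim\delta+\max_{n-M^2\le j\le n}|y(j,k)-y(n,k)|,
\end{equation}
valid for $M\lesssim1$ up to a negligible term. Indeed, by (b) we may set $\delta=0$, after which only the site $k$ matters. If $n\ge M$, we freeze $y(\cdot,k)$ at $y(z)$ and use (M). If $n<M$, the maximum includes negative times and so controls $|y(\cdot,k)|$. We then set $y=0$, and the mean vanishes by symmetry.

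\begin{lemma}\label{moment}{\rm(\textbf{Moment inequality})}
Let $M$ be as in Lemma \ref{resample}. For $z$ in a set of at most $N^C$ points, let $D(z)$ be a local function of range $R\ge M$ at $z$. Assume that $|D(z)|\le1$, that $\|D(z)\|_1\le N^C$, and that $\E[D(z)\,|\,\cG_M(z)]$ is negligible. Then, for deterministic $\varphi$ and even $q$,
$$
\Big\|\sum_z\varphi(z)D(z)\Big\|_{L^q(\mathbb P)}\le C_qR^3\|\varphi\|_2 .
$$
\end{lemma}

\begin{proof}
Let $\|\varphi\|_2=1$. List the points $z_i$ in order of nondecreasing time, and let $S_i$ be the partial sums. Write $\varphi_i=\varphi(z_i)$, and let $\psi_i$ be the sum of $|\varphi|$ over $B_{2R^2}(z_i)$. Then $\psi_i\le CR^3$ and $\sum|\varphi_i|\psi_i\le CR^6$.

Remove the terms in that box from $S_{i-1}$, and call the rest $S_i'$. By Lemma \ref{resample}(a), $\E[D(z_i)(S_i')^{q-1}]$ is negligible. Also
$$
|S_i^q-S_{i-1}^q-q\varphi_iD(z_i)(S_i')^{q-1}|\le C|\varphi_i|\psi_i(|S_{i-1}|+\psi_i)^{q-2}.
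$$
Summing shows that $m=\max_i\E S_i^q$ satisfies $m\le CR^6(m^{1-2/q}+R^{3(q-2)})$. Thus $m\le CR^{3q}$.
\end{proof}

\begin{theorem}\label{elim}{\rm(\textbf{Elimination of the chaotic variables})}
Assume {\rm(H1)} and {\rm(H2)}. There are $M_*\lesssim1$ and a translation invariant polynomial of range $M_*$,
$$
Q(y)=(\cR_0+\delta\cR_1+\delta^2\cR_2)*y+\cN(y),
$$
such that, for $n\ge M_*^2$ and up to a negligible term,
\begin{equation}\label{fourth}
\sE_{M_*}\big(g-Q(y)\big)(z)\lesssim\Big(\delta+\max_{B_{M_*^2}(z)}|y|\Big)^4 .
\end{equation}
Here $\cN$ is a homogeneous cubic. All coefficients are deterministic, and they and their derivatives in $b$ are $\lesssim1$. The terms $\cR_0*y$ and $\cN(y)$ at $z$ involve only the site $k$ and do not depend on $b$. Finally, $\sum\cR_0=b_0$ and $\cN(1)=-\lambda$, up to negligible errors.
\end{theorem}

\begin{proof}
Call a local function $F$ \emph{tame} if its range and each $\|F\|_r$ are $\lesssim1$. Say that it has \emph{order} $r$ if, for every $\zeta$, its Taylor expansion in $(\delta,y)$ at the origin has no terms of degree less than $r$.

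\emph{Step 1.} Let $F$ be tame of order $r\le3$ and range $R\ge\log^2N$, and put $M=R^2$. We construct a homogeneous polynomial $Q_r(\delta,y)$ of degree $r$, with deterministic coefficients, for which $\sE_M(F-Q_r)$ differs negligibly from a tame function of order $r+1$.

Let $\pi$ be the probability $e^{\mathcal H}d\zeta'/\int e^{\mathcal H}$ at $(\delta,y)=0$, and let $\mathsf Z(\zeta)=K*(\mathbf 1_{B'}g[0,\zeta])$. By \eqref{yprime}, the linear part of $y'$ is
$$
\hat y=y-\delta\mathsf Z(\zeta)+\delta\mathsf Z(\zeta').
$$
Write the part of $F$ of degree $r$ as a sum of terms $\mathfrak c(\zeta)\Pi(\delta,y)$, where $\Pi$ is a monomial. Then $\sE_MF$ has order $r$, and its part of degree $r$ is the sum of the terms $\pi[\mathfrak c\,\Pi(\delta,\hat y)]$. The relation between moments and cumulants gives the finite identity
\begin{equation}\label{cumulant}
\pi[\mathfrak c\,\Pi(\delta,\hat y)]=\sum_{j=0}^r\frac{\delta^j}{j!}\sum_{z_1,\dots,z_j}
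\operatorname{cum}_\pi\big(\mathfrak c,\mathsf Z(z_1),\dots,\mathsf Z(z_j)\big)\,
\pi\big[\p_{z_1}\cdots\p_{z_j}\Pi(\delta,\hat y)\big],
\end{equation}
where $\p_{z_i}=\p/\p y(z_i)$.

We show that these cumulants are independent of $\zeta$ up to negligible errors. Expand each $\mathsf Z(z_i)$ into its terms $g[0,\zeta'](z_i')$. Sites are independent under $\pi$, so a term contributes only if all the $z_i'$ lie over sites within distance $R$ of $k$.

Suppose that some $z_i'$ precedes the time $n-M/2$. As $j\le3$, the interval $[n-M/2,n-R]$ contains a gap of length $M/10$ free of the $z_i'$. The variables before the gap are functions of the digits before its midpoint, up to $O(\gamma^{M/20})$. Given those digits, (M) shows that the variables after the gap, including $\mathfrak c$, have the free law up to a negligible error. The two groups are thus independent up to a negligible error, and the cumulant is negligible.

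In the remaining terms all the $z_i'$ lie in $B_{M/2}(z)$. There, again by (M), we may replace $\pi$ by the free law. This gives deterministic numbers $\kappa(\mathfrak c;z_1,\dots,z_j)$, which approximate the cumulants in \eqref{cumulant}. They and their derivatives in $b$ are $\lesssim1$. Set
$$
Q_r=\sum_{\mathfrak c,\Pi}\ \sum_{j=0}^r\frac{\delta^j}{j!}\sum_{z_1,\dots,z_j}\kappa(\mathfrak c;z_1,\dots,z_j)\,\p_{z_1}\cdots\p_{z_j}\Pi .
$$
By \eqref{cumulant}, the part of degree $r$ of the tame function $\sE_M(F-Q_r)$ has negligible coefficients. Removing it leaves a tame function of order $r+1$.

\emph{Step 2.} Start from $F_0=g(z)$ and apply Step 1 four times. We obtain $Q_0,\dots,Q_3$, tame functions $F_r$ of order $r$, and increasing sizes $M_r$, with
$$
\E[F_r-Q_r\,|\,\cG_{M_r}(z)]=F_{r+1}
$$
up to negligible errors. Put $Q=\sum Q_r$ and $M_*=M_3$. The $\sigma$-fields decrease, so $\E[g-Q\,|\,\cG_{M_*}(z)]$ differs negligibly from $F_4$. Taylor's formula gives \eqref{fourth}.

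\emph{Step 3.} The construction is linear and commutes with the symmetry. Since $g$ is odd, $Q$ is odd in $y$ and has the stated form. At $\delta=0$, each step preserves functions of the single site $k$ and does not involve $b$.

Finally, apply \eqref{fourth} to the system with $\delta=0$ and $y^0\equiv s$, at time $N$, and take expectations. By (M),
$$
\bar g(s)-s\sum\cR_0-s^3\cN(1)\lesssim s^4
$$
up to a negligible term. Comparing $s=N^{-j}$ with $s=2N^{-j}$, for arbitrary $j$, identifies the two coefficients.
\end{proof}

Define
$$
\mathfrak r=\sE_{M_*}(g-Q),\qquad\eta=g-Q-\mathfrak r,\qquad \fm(b)=\sum(\cR_0+\delta\cR_1+\delta^2\cR_2)-b .
$$
A finitely supported kernel with sum zero is a sum of differences. Since $\cR_0$ involves one site only, we obtain
\begin{equation}\label{decomp}
G=\eta+\fm(b)\,y+\cN(y)+\sum_{i=0}^2\p_i\cR^{(i)}*y+\mathfrak r,
\end{equation}
where the kernels $\cR^{(i)}$ have range $M_*$ and
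$$
\|\cR^{(0)}\|_1\lesssim1,\qquad\|\cR^{(1)}\|_1+\|\cR^{(2)}\|_1\lesssim\delta .
$$
Also $|\fm(b_0)|+|\fm'(b)+1|\lesssim\delta$ when $\delta=N^{-2/3}$. By Lemma \ref{moment}, for $\varphi$ supported on at most $N^C$ points,
\begin{equation}\label{eta}
\sum\varphi\eta\prec\|\varphi\|_2 .
\end{equation}

\section{Homogenized macroscopic model}\label{s5}

We return to $\delta=N^{-2/3}$ and assume (H1)--(H4). Condition (H4) is removed in the proof of Theorem \ref{macro}.

We separate the recent past from the remote past at the lag $\ell=\lfloor N^{c_0}\rfloor$. Here $c_0>0$ is so small that $\ell^C\le N^{1/10}$ for the finitely many absolute exponents $C$ below. Put $\tau=\ell/N^2$, $\ell_1=\lfloor\sqrt\ell\rfloor$, and
$$
U=y/\delta,\qquad Z=(K\mathbf 1_{n\le\ell})*G,\qquad W=U-Z,\qquad Z^\circ=(K\mathbf 1_{n\le\ell-\ell_1})*g^\circ .
$$
Let $c_N=\E^\circ[\p_w\cN(w+Z^\circ)|_{w=0}]$, where $w$ is a constant field and the time is at least $2\ell$. By \eqref{k1} and the summability of the $\sigma_j$, we have $c_N\lesssim1$. Define the critical parameter $b_c$ by
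\begin{equation}\label{bc}
\delta^{-2}\fm(b_c)+c_N=3\lambda C_\tau .
\end{equation}
For large $N$ there is exactly one solution in $[b_0-1,b_0+1]$, and $b_c-b_0\lesssim\delta$. We take $b=b_c-a\delta^2$. Then $\fm=\fm(b)\lesssim\delta^2$, and
$$
a_N:=\delta^{-2}\fm+c_N-3\lambda C_\tau\longrightarrow a .
$$

\begin{lemma}\label{apriori}{\rm(\textbf{Size of the solution})}
Uniformly for all times, $|V|+|y|\prec\delta$. Consequently $G=\eta+O_\prec(\delta)$ and $\eta=g^\circ+O_\prec(\delta)$.
\end{lemma}

\begin{proof}
Put $\bar G(s)=\bar g(s)-b_0s$. By (H3) and (H4), $s\bar G(s)\le-cs^4$ on bounded sets. Fix $n$ and let $n_1=(n-N^2)_+$. Suppose that on $[n_1,n]$ we have $G=\bar G(V)+G_1+G_2$ with
$$
|G_1|\le\varepsilon^3,\qquad
|I|\le\varepsilon,\qquad I(j):=\beta\delta\sum_{n_1\le j'<j}p_{j-1-j'}*G_2(j'),
$$
where $\delta\le\varepsilon\le1$. We claim that $|V(n)|\le C\varepsilon$.

The function $v=V-I$ satisfies $v(j+1)=p*v+\beta\delta(\bar G(v+I)+G_1)$. The right side is increasing in $v$, because $p(0)>0$. Let $m_j=\max\{\max_kv(j,k),C_2\varepsilon\}$, with $C_2$ large. Then
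$$
m_{j+1}\le\max\{m_j-c\delta m_j^3,\;C_2\varepsilon\}.
$$
After $N^2$ steps, $m_j\le C_2\varepsilon+C(\delta N^2)^{-1/2}\le C\varepsilon$. If $n_1=0$, this bound holds from the start. The same argument applies to $-v$, which proves the claim.

First take $G_2=g-\sE_{M_*}g$. By \eqref{frozen} and Lemma \ref{bounded}, $G_1\lesssim\delta$. By Lemma \ref{moment} and \eqref{k1}, $I\prec\delta$. Hence $V\prec\delta^{1/3}$.

Now suppose $V\prec\delta^s$, with $1/3\le s\le1$, and use \eqref{decomp}. Put into $G_2$ the term $\eta$, the three differences, and the part of $\mathfrak r$ before time $M_*^2$. That part is $\lesssim\delta$, by \eqref{frozen} and Lemma \ref{bounded}. Summation by parts, Lemma \ref{kernel} and \eqref{eta} give
$$
I\prec\delta+\delta^{1+s}+\delta^{2+s}N\prec\delta+\delta^{1/2+s}.
$$
Since $\cN$ involves one site, Lemma \ref{bounded} gives $\cN(y)=-\lambda V^3+O_\prec(\delta^{1+2s})$. With \eqref{fourth}, this yields $G_1\prec\delta^{4s}+\delta^{1+2s}$. So $s$ improves to $\min\{4s/3,(1+2s)/3\}$. The iterates of this map tend to $1$, which proves $V\prec\delta$.

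The other assertions follow from Lemma \ref{bounded}, \eqref{frozen} and the definition of $\eta$.
\end{proof}

Fix $T$ and an arbitrary integer $n_1\ge0$, which may depend on $N$. We work in the window $[n_1,n_1+TN^2]\times\Lambda$. All estimates are uniform in $n_1$.

\begin{lemma}\label{gauss}{\rm(\textbf{Gaussian approximation})}
Let $\varphi$ be supported in the window, with $\|\varphi\|_2\lesssim1$ and $\|\p_0\varphi\|_2\lesssim\ell^{-1/2}$. Let $\mathsf N$ be a centered Gaussian variable of variance $\sigma^2\|\varphi\|_2^2$. For every integer $q\ge1$,
$$
\E\Big[\Psi\Big(\sum\varphi\eta\Big)^q\Big]=\E\Psi\cdot\E\,\mathsf N^q+O_\prec(\ell^{-1/4}).
$$
Here either $\Psi=1$, or $\Psi$ is a function of $y(n_2,\cdot)$ with values in $[0,1]$ and Lipschitz constant at most $N^C$, and $\varphi$ vanishes before time $n_2+\ell$.
\end{lemma}

\begin{proof}
Note that $\sup_n\|\varphi(n)\|_2^2\le2\|\varphi\|_2\|\p_0\varphi\|_2\lesssim\ell^{-1/2}$. Define $z_i$, $\varphi_i$ and $S_i$ as in Lemma \ref{moment}. All partial sums are $\prec1$.

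Let $R=M_*^2$, which is the range of $\eta$, and let $M=4R$. Let $S_i'$ and $S_i''$ be $S_{i-1}$ with the terms in $B_{2R}(z_i)$ and in $B_{R+M^2}(z_i)$ removed, respectively. Let $\psi_i$ be the sum of $|\varphi|$ over the larger box. By Lemma \ref{resample}(a), $\E[\Psi\eta(z_i)(S_i')^{q-1}]$ is negligible. Taylor's formula therefore gives
$$
\E[\Psi(S_i^q-S_{i-1}^q)]=q(q-1)\,\E[\Psi\,\Theta_i\,(S_i'')^{q-2}]+O_\prec(|\varphi_i|\psi_i^2)
$$
up to a negligible term, where
$$
\Theta_i=\varphi_i\eta(z_i)(S_{i-1}-S_i')+\tfrac12\varphi_i^2\eta(z_i)^2 .
$$
The errors sum to $O_\prec(\|\varphi\|_\infty)=O_\prec(\ell^{-1/4})$. The terms with time less than $M$ sum to $O_\prec(\ell^{-1/2})$.

In the other terms, $\Psi$ and $S_i''$ are $\cG_M(z_i)$-measurable up to negligible errors, so we may condition $\Theta_i$. Replace $\eta$ by $g^\circ$, and set $(\delta,y)=0$ in $\sE_M$. By Lemmas \ref{resample}(b) and \ref{apriori} and by (M),
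$$
\E[\Theta_i\,|\,\cG_M(z_i)]=\frac{\varphi_i}2\Big(\sigma_0\varphi_i+2\sum_{j=1}^{2R}\sigma_j\,\varphi(z_i-(j,0))\Big)+O_\prec(\delta|\varphi_i|\psi_i).
$$
Replacing the right side by $\sigma^2\varphi_i^2/2$ costs $O_\prec(\|\varphi\|_2\|\p_0\varphi\|_2+\delta)$ in total. We conclude that
$$
\E[\Psi S_i^q]=\binom q2\sigma^2\sum_{j\le i}\varphi_j^2\,\E[\Psi S_{j-1}^{q-2}]+O_\prec(\ell^{-1/4}).
$$
This is the recursion for Gaussian moments, with the integral replaced by a Riemann sum of mesh $\|\varphi\|_\infty^2$. Induction on $q$ completes the proof.
\end{proof}

Since $\delta^3=N^{-2}$, the reaction terms in \eqref{decomp} equal $N^{-2}F$, where $F=\delta^{-2}\fm U+\cN(U)$. We next average $F$ over the recent past.

\begin{lemma}\label{replace}
Let $\varphi$ be supported in the window, with $\sup_n\|\varphi(n)\|_1\le N^{-2}$. Then
$$
\sum\varphi\,\big\{F+\lambda W^3-(3\lambda C_\tau+a_N)W\big\}\prec\ell^{-1/4}.
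$$
\end{lemma}

\begin{proof}
We have $W=\delta^{-1}y^0+(K\mathbf 1_{n>\ell})*G$. Lemmas \ref{kernel} and \ref{apriori} and the bound \eqref{eta} give, for $n\ge1$,
$$
|Z|+|W|\prec1,\qquad \p_0W\prec\ell^{-1/2},\qquad Z-Z^\circ\prec(\ell_1/\ell)^{1/2}+\ell\delta\prec\ell^{-1/4}.
$$
The times before $2\ell$ contribute $O_\prec(\tau)$ and are discarded. At later times, since $\cN$ involves one site and $M_*+1$ times,
$$
F(z)=-\lambda W(z)^3+\delta^{-2}\fm W(z)+\sum_{j=0}^2W(z)^j\,\Xi_j(z)+O_\prec(\ell^{-1/4}).
$$
The $\Xi_j$ are polynomials in $Z^\circ$, obtained by expanding $\cN(W(z)+Z^\circ)+\delta^{-2}\fm Z^\circ(z)$. The polynomials $\Xi_0$ and $\Xi_2$ are odd, so their free means vanish. The free mean of $\Xi_1$ is $c_N$.

We resample a box of size $M=\ell-\lfloor\ell_1/2\rfloor$. By \eqref{k1}, the spatial tails of the kernels in $Z$ and $Z^\circ$ beyond $M$ are negligible, and we drop them. Then $\Xi_j$ has range $M$, satisfies $\|\Xi_j\|_1\le\ell^C$, and involves only times at least $\ell_1/3$ after the bottom of the box. Lemmas \ref{resample}(b) and \ref{apriori} and (M) give
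$$
\sE_M\Xi_j=\E^\circ\Xi_j+O_\prec(\ell^C\delta).
$$
On the other hand, $W(z)$ involves $G$ only at times at least $\ell_1/2$ before the bottom of the box. By Lemma \ref{resample}(a), it is $\cG_M(z)$-measurable up to a negligible error. It is also a local function of range $\ell$, since $W=U-Z$.

Let $\widetilde W$ be a smooth truncation of $W$ at height $\ell$. It equals $W$ outside an event of negligible probability. Lemma \ref{moment} applies to $\ell^{-C}\widetilde W^j(\Xi_j-\sE_M\Xi_j)$, with $R=\ell^2$. Hence
$$
\sum\varphi\,W^j(\Xi_j-\sE_M\Xi_j)\prec\ell^C\|\varphi\|_2\prec\ell^C/N .
$$
Since $\delta^{-2}\fm+c_N=3\lambda C_\tau+a_N$, the lemma follows.
\end{proof}

We can now derive the macroscopic equation. For a lattice field $f$, write
$$
\mathcal Pf(n)=\beta\sum_{n_1\le j<n-\ell}p_{n-1-j}*f(j),\qquad X=\mathcal P\eta .
$$
By \eqref{k2}, \eqref{eta} and Lemma \ref{apriori}, we have $(J\mathbf 1_{n>\ell})*G\prec\ell^{-1/2}$. Therefore
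$$
W(n)=\delta^{-1}p_{n-n_1}*V(n_1)+\mathcal PG(n)+O_\prec(\ell^{-1/2})
$$
for $n\ge n_1+\ell$, and throughout the window if $n_1=0$. Insert \eqref{decomp}. The remainder $\mathfrak r$ contributes $O_\prec(N^2\delta^4+\delta)=O_\prec(\delta)$. After summation by parts, the time difference contributes $O_\prec(\delta)$, and the space differences contribute $O_\prec(\delta^2N)=O_\prec(\delta^{1/2})$. Thus
\begin{equation}\label{Weq}
W(n)=\delta^{-1}p_{n-n_1}*V(n_1)+X(n)+N^{-2}\mathcal PF(n)+O_\prec(\ell^{-1/2}).
\end{equation}

From here on, lattice fields are viewed as step functions of $(t,x)\in[0,T]\times\T^2$, through $z=(n_1+\lfloor N^2t\rfloor,\lfloor Nx\rfloor)$. Let $\phi_N=\phi_0$ if $n_1=0$, and $\phi_N=\delta^{-1}P_{N^{-2}}V(n_1)$ otherwise. Define
$$
v_N(t)=P_t\phi_N+\beta\int_0^tP_{t-s}\big[-\lambda W^3+(3\lambda C_\tau+a_N)W\big](s)\,ds .
$$
By \eqref{llt}, the rescaled kernel $p_m$, for $m\ge\ell$, differs from the heat kernel by $\lesssim m^{-1/2}$ in $L^1(\T^2)$. So \eqref{Weq} and Lemma \ref{replace} give
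\begin{equation}\label{split}
U=X+v_N+Z+O_\prec(\ell^{-1/4})
\end{equation}
for $t\ge\tau$, and for all $t$ if $n_1=0$. The fields $X$, $v_N$ and $W$ are all $\prec1$. Hence $v_N$ solves \eqref{dpd} with the data
\begin{equation}\label{data}
\mathbf X_N=H(X,C_\tau),\qquad a_N,\qquad f_N\to0\ \text{ in }L^q(0,T;L^\infty)\text{ in probability}.
\end{equation}

\begin{lemma}\label{wick}{\rm(\textbf{Convergence of the driving terms})}
For small $\alpha>0$ and large even $q$, the pair $(X,\mathbf X_N)$ converges in distribution to $(X_1,\mathbf X)$ in $D([0,T];\cC^{-\alpha})\times\mathcal X$. Moreover $\sup_{t\le T}\|Z(t)\|_{\cC^{-\alpha}}\to0$ in probability.
\end{lemma}

\begin{proof}
Each value $X(t,x)$ has the form $\sum\varphi\eta$, and $\varphi$ satisfies the hypotheses of Lemma \ref{gauss} by Lemma \ref{kernel}. By \eqref{llt}, the step function $N^2\varphi$ differs from $\beta\mathbf 1_{t-s>\tau}P_{t-s}(x-\cdot)$ by $\lesssim\ell^{-1/2}$ in $L^2([0,T]\times\T^2)$. By polarization, for each fixed $m$ and uniformly in the points,
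\begin{equation}\label{mixed}
\E\prod_{i=1}^mX(t_i,x_i)=\E\prod_{i=1}^mX^\tau(t_i,x_i)+O_\prec(\ell^{-1/4}).
\end{equation}

Since $\alpha$ is arbitrarily small, Besov embedding allows us to work in $B^{-\alpha}_{q,q}$. Its norm is given by $\sum_j2^{-j\alpha q}\int(\Delta_jf)^q$, and the Littlewood--Paley blocks $\Delta_j$ have kernels bounded in $L^1$. Thus
$$
\E\int_0^T\|H(X,C_\tau)-H(X_{(r)},C_{(r)})\|^q_{B^{-\alpha}_{q,q}}\,dt
$$
is an integral of moments as in \eqref{mixed}, with total weight $\lesssim1$ for fixed $r$. It differs by $o(1)$ from the same expression for $X^\tau$. By Lemma \ref{known}(a), it tends to zero as $N\to\infty$ and then $r\to0$.

For fixed $r$, \eqref{mixed} shows that all moments of $X_{(r)}$ and of its derivatives converge to those of the Gaussian field $(X_1)_{(r)}$. Hence $X_{(r)}$ converges in distribution in $C([0,T]\times\T^2)$. These two facts give $\mathbf X_N\to\mathbf X$ in distribution.

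For tightness of $X$, take $s,t\in N^{-2}\Z$. The block $\Delta_j$ averages lattice values with weights of $\ell^2$ norm at most $C2^j/N$. By \eqref{k2} and \eqref{eta},
$$
\Delta_j(X(t)-X(s))\prec\min\{1,2^j|t-s|^{1/2}\}.
$$
So $\E\|X(t)-X(s)\|^q_{B^{-\alpha}_{q,q}}\prec|t-s|^3$ if $\alpha q\ge12$. For $|t-s|\le\ell^{-1/10}$, this is at most $C|t-s|^2$. For larger increments, the bound $C|t-s|^2$ follows from \eqref{mixed} and Lemma \ref{known}(a). Kolmogorov's criterion gives tightness with continuous limit paths. The limit is identified by the first component of $\mathbf X_N$.

In the same way, $\Delta_jZ\prec\min\{1,2^j\ell^{1/2}/N\}+\ell\delta$. A union bound over the lattice times proves the last assertion.
\end{proof}

The main result of the section follows.

\begin{theorem}\label{macro}{\rm(\textbf{Homogenized macroscopic model})}
Assume {\rm(H1)--(H3)}. There is a sequence $b_c(N)=b_0+O(N^{-2/3}\log^CN)$ with the following property. Let $a\in\R$ and $\phi_0\in C^\infty(\T^2)$, and consider the deterministic system \eqref{micro} with $b=b_c(N)-aN^{-4/3}$. Then, for all $T>0$ and $\alpha>0$, the field $\Phi_N$ converges in distribution in $D([0,T];\cC^{-\alpha})$ to the solution of
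$$
\p_t\Phi=\operatorname{div}(A\nabla\Phi)+\beta\big(a\Phi-\lambda:\!\Phi^3\!:+\,\sigma\xi\big),\qquad\Phi(0)=\phi_0 .
$$
The constants $A$, $\beta$, $\lambda$ and $\sigma$ are those of \S\ref{s2}. Under {\rm(H4)}, one may take $b_c$ from \eqref{bc}.
\end{theorem}

\begin{proof}
Under (H4), take $n_1=0$. The assertion follows from \eqref{split}, \eqref{data}, Lemma \ref{wick} and the continuity in Lemma \ref{known}(b).

In general, (H3) gives $y_*>0$ such that $y(\bar g(y)-b_0y)<0$ for $0<|y|\le2y_*$. Choose an odd, smooth, nondecreasing function $\chi$ that equals $y$ on $[-y_*,y_*]$, is constant for large $y$, and satisfies $|\chi(y)|\le\min\{|y|,2y_*\}$. Replace $h_\omega$, $g_\omega$ and $b$ by
$$
h_\omega(x,\chi(y)),\qquad g_\omega(\theta,\chi(y))+(1-b_0)\chi(y),\qquad b+1-b_0 .
$$
The new system satisfies (H1)--(H4), with $1$ in place of $b_0$ and with the same $\lambda$ and $\sigma$. The two systems have the same orbits as long as $|y|\le y_*$. By Lemma \ref{apriori} for the new system, this holds up to time $TN^2$ outside an event of negligible probability.
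\end{proof}

\begin{remark}\label{example}
Let $T_y$ be the conjugate $F_y^{-1}(2F_y(\theta)\bmod1)$ of the doubling map, where
$$
F_y(\theta)=\theta+\frac{\tanh y}{8\pi}(1-\cos2\pi\theta),
$$
and let $g=\sin2\pi\theta$. These are analytic circle maps, and {\rm(H1)} holds with $\gamma=5/6$. The invariant density is $F_y'$, so $\bar g(y)=\frac18\tanh y$. All of {\rm(H1)--(H4)} hold, with $b_0=1/8$, $\lambda=1/24$ and $\sigma^2=1/2$.
\end{remark}

\begin{remark}
The solution in the bulk has the same limit. Fix a wave vector $\kappa=2\pi j/N$, with $j\in\Z^2$. The corresponding Floquet component of $u$ solves $\p_t\hat u=-\mathcal L_\kappa\hat u+\delta\widehat Gf_\kappa$, where $\widehat G=N^{-2}\sum_ke^{-i\kappa\cdot k}G\prec\delta$. By the spectral gap of $\mathcal L_\kappa$, the function $\hat u(t)$ is constant on the cell up to $O_\prec(\delta^2)$. Hence each Fourier coefficient of the zero extension of $\delta^{-1}u(N^2t,N\cdot)$ equals $|Y^*|$ times that of $\Phi_N$, up to an error tending to zero in probability.
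\end{remark}

\begin{remark}
Suppose that the branches $h_\omega$ are affine in $x$ and that $g_\omega$ does not depend on $\theta$. Then, given the past, the holes choose their fluxes independently at each step. So Theorem \ref{macro} also covers random dynamical boundary conditions whose noise is microscopic and depends on the state.
\end{remark}

\section{Homogenized macroscopic dynamics for long times}\label{s6}

The estimates of \S\ref{s5} do not depend on the starting time $n_1$. They therefore apply at times that grow arbitrarily fast with $N$.

Assume (H1)--(H4), and let $t_N\to\infty$. Fix $T$ and an integer $T_0\ge2$. Take $n_1=\lfloor N^2t_N\rfloor-N^2T_0$, and use a window of macroscopic length $T_0+T+1$. We know only that $\phi_N\prec1$. Nevertheless $v_N(1)$ is tight in $\cC^{1/2}$, by \eqref{data}, Lemma \ref{wick} and the last assertion of Lemma \ref{known}(b).

Pass to a subsequence along which $(X,\mathbf X_N,v_N(1))$ converges in distribution. Apply Lemma \ref{known}(b) from time $1$ onwards. By \eqref{split}, the field $U$ converges for $t\ge1$ to $\Phi=X_1+v$, where $v$ solves \eqref{dpd} with $f=0$. Thus $\Phi$ solves \eqref{limit} from the random datum $\Phi(1)$.

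We check that this datum is independent of the later noise. Let $\psi$ be a smooth test function with compact support in $\{1<t<T_0+T+1\}$, and put $\psi^*=(-\p_t-\operatorname{div}A\nabla)\psi$. Then $\beta\sigma\xi(\psi)=\langle X_1,\psi^*\rangle$. The kernel comparison preceding \eqref{mixed}, together with \eqref{eta}, gives
$$
\langle X,\psi^*\rangle=\beta N^{-2}\sum_z\psi(z)\eta(z)+O_\prec(\ell^{-1/2}).
$$
Apply Lemma \ref{gauss} to the sum on the right, with $\Psi$ a Lipschitz function of $U(1)\in\cC^{-\alpha}$ taking values in $[0,1]$. In the limit, weighting by $\Psi(\Phi(1))$ does not change the Gaussian law of $\xi(\psi)$. As $\Psi$ and $\psi$ are arbitrary, the independence follows.

By Lemma \ref{known}(c), the law of $\Phi$ after time $T_0$ is within $Ce^{-cT_0}$ in total variation of the law of the stationary solution. Rounding $t_N$ has no effect, since the limit paths are continuous. Since $T_0$ and the initial subsequence were arbitrary, we have proved the following result.

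\begin{theorem}\label{long}{\rm(\textbf{Macroscopic equilibrium})}
Assume {\rm(H1)--(H4)}, and let $b=b_c-aN^{-4/3}$ with $b_c$ from \eqref{bc}. For every sequence $t_N\to\infty$ and all $T,\alpha>0$, the process $\Phi_N(t_N+\cdot)$ converges in distribution in $D([0,T];\cC^{-\alpha})$ to the stationary solution of \eqref{limit}. In particular, the law of $\Phi_N(t_N)$ converges to the $\Phi^4_2$ measure $\varpi$.
\end{theorem}

\begin{coro}\label{ergodic}
Under the same assumptions, let $f$ be bounded and continuous on $\cC^{-\alpha}$. Let $\Phi$ solve \eqref{limit} with $\Phi(0)=\phi_0$. Then
$$
\lim_{N\to\infty}\ \sup_{t\ge0}\big|\E f(\Phi_N(t))-\E f(\Phi(t))\big|=0,
$$
$$
\lim_{N\to\infty}\ \limsup_{T\to\infty}\ \E\Big|\frac1T\int_0^Tf(\Phi_N(t))\,dt-\int f\,d\varpi\Big|=0 .
$$
\end{coro}

\begin{proof}
For the first assertion, choose times $t_N$ that come within $1/N$ of the supremum. Along a subsequence on which they converge, apply Theorem \ref{macro}. Along a subsequence on which they diverge, apply Theorem \ref{long} and Lemma \ref{known}(c).

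For the second, divide $[0,T]$ into blocks of a fixed length $T_1$. The sequence $t_N$ in Theorem \ref{long} is arbitrary. Hence the upper limit in question is at most the corresponding expectation for a single block of the stationary solution. This tends to zero as $T_1\to\infty$, by the ergodic theorem.
\end{proof}

\begin{remark}
The proof uses dimension two, the symmetry {\rm(H2)} and uniform expansion. The shift $b_c-b_0$ is defined by \eqref{bc} and is not computed in closed form. In dimension three the expected limit is the $\Phi^4_3$ equation, which we do not obtain. There the divergences are polynomial, and the errors of size $\ell^{-1/4}$ above would no longer be harmless.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Baladi} V. Baladi, \emph{Positive Transfer Operators and Decay of Correlations}, World Scientific, 2000.

\bibitem{Beck} C. Beck, Chaotic quantization of field theories, \emph{Nonlinearity} 8 (1995).

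\bibitem{BEM} H. Bessaih, Y. Efendiev and F. Maris, Homogenization of the evolution Stokes equation in a perforated domain with a stochastic Fourier boundary condition, arXiv:1402.6374.

\bibitem{BK96} J. Bricmont and A. Kupiainen, High temperature expansions and dynamical systems, \emph{Comm. Math. Phys.} 178 (1996).

\bibitem{BK13} J. Bricmont and A. Kupiainen, Diffusion in energy conserving coupled maps, \emph{Comm. Math. Phys.} 321 (2013); arXiv:1102.3831.

\bibitem{BS} L. A. Bunimovich and Ya. G. Sinai, Spacetime chaos in coupled map lattices, \emph{Nonlinearity} 1 (1988).

\bibitem{CLO} G. Canestrari, C. Liverani and S. Olla, Heat equation from a deterministic dynamics, arXiv:2310.13338.

\bibitem{CDZ} G. Chen, J. Duan and J. Zhang, Effective dynamics of stochastic wave equation with a random dynamical boundary condition, arXiv:1205.5948.

\bibitem{CX} Y. Chen and W. Xu, Periodic homogenisation for $P(\phi)_2$, arXiv:2311.16398.

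\bibitem{Cheng} R. Cheng, Propagation of chaos and Gaussian fluctuations for mean-field coupled maps, arXiv:2608.25772.

\bibitem{DPD} G. Da Prato and A. Debussche, Strong solutions to the stochastic quantization equations, \emph{Ann. Probab.} 31 (2003).

\bibitem{DSL} J. De Simoi and C. Liverani, Limit theorems for fast-slow partially hyperbolic systems, \emph{Invent. Math.} 213 (2018).

\bibitem{Dol} D. Dolgopyat, Averaging and invariant measures, \emph{Mosc. Math. J.} 5 (2005).

\bibitem{DL} D. Dolgopyat and C. Liverani, Energy transfer in a fast-slow Hamiltonian system, \emph{Comm. Math. Phys.} 308 (2011).

\bibitem{Egolf} D. A. Egolf, Equilibrium regained: from nonequilibrium chaos to statistical mechanics, \emph{Science} 287 (2000), 101--104.

\bibitem{EKY} L. Erd\H os, A. Knowles and H.-T. Yau, Averaging fluctuations in resolvents of random band matrices, \emph{Ann. Henri Poincar\'e} 14 (2013).

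\bibitem{GMK} G. Gielis and R. S. MacKay, Coupled map lattices with phase transition, \emph{Nonlinearity} 13 (2000).

\bibitem{GM} G. A. Gottwald and I. Melbourne, Homogenization for deterministic maps and multiplicative noise, arXiv:1304.6222.

\bibitem{GL} S. Gou\"ezel and C. Liverani, Banach spaces adapted to Anosov systems, \emph{Ergodic Theory Dynam. Systems} 26 (2006).

\bibitem{HS} M. Hairer and H. Singh, Homogenisation of singular SPDEs, arXiv:2510.19339.

\bibitem{HX} M. Hairer and W. Xu, Large-scale behavior of three-dimensional continuous phase coexistence models, \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{KM} D. Kelly and I. Melbourne, Deterministic homogenization for fast-slow systems with chaotic noise, \emph{J. Funct. Anal.} 272 (2017), 4063--4102.

\bibitem{KKP} A. M. Khorunzhy, B. A. Khoruzhenko and L. A. Pastur, Asymptotic properties of large random matrices with independent entries, \emph{J. Math. Phys.} 37 (1996).

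\bibitem{MH} J. Miller and D. A. Huse, Macroscopic equilibrium from microscopic irreversibility in a chaotic coupled-map lattice, \emph{Phys. Rev. E} 48 (1993), 2528--2535.

\bibitem{MW1} J.-C. Mourrat and H. Weber, Convergence of the two-dimensional dynamic Ising--Kac model to $\Phi^4_2$, \emph{Comm. Pure Appl. Math.} 70 (2017); arXiv:1410.1179.

\bibitem{MW2} J.-C. Mourrat and H. Weber, Global well-posedness of the dynamic $\Phi^4$ model in the plane, \emph{Ann. Probab.} 45 (2017), 2398--2476.

\bibitem{Rio} E. Rio, \emph{Asymptotic Theory of Weakly Dependent Random Processes}, Springer, 2017.

\bibitem{SX} H. Shen and W. Xu, Weak universality of dynamical $\Phi^4_3$: non-Gaussian noise, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 6 (2018).

\bibitem{TW} P. Tsatsoulis and H. Weber, Spectral gap for the stochastic quantization equation on the 2-dimensional torus, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018); arXiv:1609.08447.

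\bibitem{WCD} W. Wang, D. Cao and J. Duan, Effective macroscopic dynamics of stochastic partial differential equations in perforated domains, arXiv:math/0703709.

\bibitem{WD} W. Wang and J. Duan, Homogenized dynamics of stochastic partial differential equations with dynamical boundary conditions, \emph{Comm. Math. Phys.} 275 (2007); arXiv:math/0703537.

\end{thebibliography}

\end{document}
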